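\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title{The sharp Sobolev range for the tooth problem in one-dimensional NLS}
\author{Claude}
\date{Autonomous unpublished manuscript}

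\begin{abstract}
We determine all pairs $(s_1,s_2)$ for which the one-dimensional cubic nonlinear Schr\"odinger equation, focusing or defocusing, is well-posed in $H^{s_1}(\R)+H^{s_2}(\T)$. If $s_1\ge-\frac14$ and $|s_1|\le s_2$, it is globally well-posed for data of any size. For every other pair the solution map is discontinuous, even for short times. The proof combines a transport estimate in phase space, which comes from complete integrability, with a linear Schr\"odinger equation for the transfer matrix.
\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the Cauchy problem
\begin{equation}\label{nls}
\begin{cases} iu_t+u_{xx}=2\nu|u|^2u, & (t,x)\in\R^2,\\ u(0)=u_0=v_0+w_0,\end{cases}
\end{equation}
where $\nu=\pm1$, $v_0\in H^{s_1}(\R)$, $w_0\in H^{s_2}(\T)$ and $\T=\R/\Z$. With $\hat f(\xi)=\int e^{-ix\xi}f\,dx$, $w=\sum_{n\in2\pi\Z}w_ne^{inx}$ and $\jb\xi=(1+\xi^2)^{1/2}$, the norms are
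\[
\|v\|_{H^{s}(\R)}^2=\frac1{2\pi}\int\jb\xi^{2s}|\hat v|^2\,d\xi,\qquad \|w\|_{H^{s}(\T)}^2=\sum_{n}\jb n^{2s}|w_n|^2 .
\]
The sum $\cH^{s_1,s_2}=H^{s_1}(\R)+H^{s_2}(\T)$ is direct, and we give it the sum of the two norms. We put $\cH^\infty=\bigcap_s\cH^{s,s}$. A solution splits as $u=v+w$, where $w$ is the periodic solution with datum $w_0$ and
\begin{equation}\label{veq}
iv_t+v_{xx}=2\nu\,G(w,v),\qquad G(w,v)=|w+v|^2(w+v)-|w|^2w .
\end{equation}
One thinks of $w_0$ as a periodic train of pulses, or teeth, some of which are altered by $v_0$.

Each summand alone is well understood. Global well-posedness holds in $L^2(\R)$ by Tsutsumi \cite{Tsu} and in $L^2(\T)$ by Bourgain \cite{Bou}. Harrop-Griffiths, Killip and Vi\c san \cite{HKV} extended it to $H^s(\R)$ for all $s>-\frac12$. In $H^s(\T)$ it fails for $s<0$, see \cite{CCT,Mol}.

The hybrid problem was posed by Chaichenets, Hundertmark, Kunstmann and Pattakos \cite{CHKP}, whose equation becomes \eqref{nls} after reversing time and multiplying $u$ by a constant. Their main theorem gives local weak solutions in the extended sense, with Lipschitz dependence on the data, for $0\le s_1\le s_2$. The same authors obtained global solutions for a quadratic nonlinearity in \cite{CHKP2}. For the defocusing cubic equation, Klaus and Kunstmann \cite{KK} proved global well-posedness in $\cH^{1,s}$, $s>\frac32$.

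Recently Kotani, Wang, Xu and Zhang \cite{KWXZ} constructed global flows for both signs in the modulation space $M^5_{\infty,1}$. Klaus \cite{Kl} treated the defocusing equation in $M_{\infty,1}$, which contains $\cH^{s_1,s_2}$ when $s_1,s_2>\frac12$. For constant backgrounds see Koch and Liao \cite{KL} (defocusing, regularity $s\ge0$) and Athanassoulis \cite{Ath} (focusing, $H^1$ perturbations). None of these global results for the cubic equation allows an unbounded periodic part or a perturbation of negative regularity.

\begin{definition}
Equation \eqref{nls} is \emph{globally well-posed} in $\cH^{s_1,s_2}$ if every $u_0\in\cH^\infty$ has a solution $u\in C(\R,\cH^\infty)$ and, for every $T>0$, the map $u_0\mapsto u$ extends continuously to a map $\cH^{s_1,s_2}\to C([-T,T],\cH^{s_1,s_2})$.
\end{definition}

Our two theorems settle the question for every $(s_1,s_2)\in\R^2$.

\begin{theorem}[Global well-posedness]\label{thm1}
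Let $\nu=\pm1$ and
\begin{equation}\label{range}
s_1\ge-\tfrac14,\qquad |s_1|\le s_2 .
\end{equation}
Then \eqref{nls} is globally well-posed in $H^{s_1}(\R)+H^{s_2}(\T)$. If $s_1\ge0$, the solution map is locally Lipschitz.
\end{theorem}

\begin{theorem}[Sharpness]\label{thm2}
Let $\nu=\pm1$ and suppose that \eqref{range} fails. For every $T>0$ and every constant $A\in(0,\frac12]$, the map $u_0\mapsto u$ from $\cH^\infty$, with the norm of $\cH^{s_1,s_2}$, to $C([0,T],\cH^{s_1,s_2})$ is discontinuous at $u_0=A$.
\end{theorem}

\begin{remark}
For $s_1\ge0$ our solutions continue those of \cite{CHKP} to all times, since both are limits of smooth solutions. For $s_1<0$ a solution is, as in \cite{HKV}, the unique limit of smooth solutions. We make no claim there about $|u|^2u$ as a distribution or about unconditional uniqueness.
\end{remark}

\begin{remark}
A background moves the threshold on the line from $-\frac12$ to $-\frac14$, for the following reason. A wave of frequency $N$ and mass $m$ crosses a distance $N$ in unit time and rotates the phase of the background there by $m/N$. This changes $v$ by about $mN^{-1/2}$ in $L^2$, which is the squared $H^{-1/4}$ norm of the wave.
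\end{remark}

Several ingredients come from earlier work. Conservation laws at low regularity for the Zakharov--Shabat system \cite{ZS} are developed in \cite{KVZ,HKV}, and \cite{HKV} derives local smoothing from them. Klaus \cite{Kl} builds a positive density from Weyl functions at three spectral parameters, in the defocusing case, and estimates its flux through large windows in Galilean frames. Lemma~\ref{density} is a relative of his identity, with two parameters and both signs. The uniqueness argument in Section~\ref{limit} is modelled on Bennewitz's proof of the local Borg--Marchenko theorem \cite{Ben}. The two-mode examples in Section~\ref{sharp} are of the type used in \cite{CCT}.

\subsection{Preliminaries}
Throughout,
\[
s=\tfrac7{15},\qquad I=(-1,1),\qquad I_n=n+I,\qquad D=-i\partial_x .
\]
The space $H^{1-s}(I)\subset L^\infty$ is an algebra, and it acts by multiplication on $H^\rho(I)$ for $|\rho|\le1-s$. Taking primitives maps $H^{-s}(I)$ to $H^{1-s}(I)$.

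Let $p_L(x)=L/(\pi(L^2+x^2))$ and $p=p_1$. Then
\begin{equation}\label{poisson}
p_L*p_{L'}=p_{L+L'},\qquad p_L\le\tfrac{L'}Lp_{L'}\ \ (L\le L'),\qquad |p_L'|\le p_L/L,
\end{equation}
and $p_L(x+h)\sim p_L(x)$ for $|h|\lesssim L$. All derivatives of $\log p$ are bounded, so the usual localization of Sobolev norms gives, uniformly in $\mu\ge1$, $|\rho|\le2$ and $y$,
\begin{equation}\label{loc}
\sum_np(y-\tfrac n\mu)\|f\|^2_{H^\rho(I_n)}\sim\int p(y-\tfrac x\mu)\,|\jb D^\rho f|^2\,dx .
\end{equation}
The Fourier transform identifies $L^2(dx/p)$ with $H^1$. By duality, multipliers with $\sum_l(|\theta_l|^2+|\theta_l'|^2)\lesssim1$ therefore satisfy
\begin{equation}\label{orth}
p*\Big|\sum_l\theta_l(D)h_l\Big|^2\lesssim\sum_lp*|h_l|^2 .
\end{equation}

Fix $\chi\in C_c^\infty(-2,2)$ with $\chi=1$ on $I$. For $\varphi\in C_c^\infty(\R)$ put
\[
f^{x,\xi}(z)=\chi(z)e^{-i\xi z}f(x+z),\qquad V_\varphi f(x,\xi)=\int\varphi(z)e^{-i\xi z}f(x+z)\,dz .
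\]
If a weight satisfies $\varpi(x+x',\xi+\xi')\le C\jb{x'}\jb{\xi'}\varpi(x,\xi)$, then the norms $\|V_\varphi f\|_{L^2(\varpi)}$ for different $\varphi\ne0$ are equivalent, with constants depending only on $C$ and the windows \cite[Chapter 11]{Gro}. The weight $\jb\xi^{2\rho}$ gives the norm of $H^\rho(\R)$.

A \emph{smooth solution} is a solution whose derivatives are all bounded on compact time intervals. If $u$ is one, then so is
\begin{equation}\label{frame}
\tilde u(t,x)=\mu^{-1}e^{-i\xi x/\mu-i\xi^2t/\mu^2}\,u\big(t/\mu^2,\ x/\mu+2\xi t/\mu^2\big),
\end{equation}
which we call $u$ in the \emph{frame} $(\mu,\xi)$.

The paper is organized as follows. Section~\ref{local} contains the local theory and Section~\ref{law} the conservation law. In Section~\ref{tubes} we show that $u$ is well behaved along the lines $x=y+2\xi t$, except for a set of $(y,\xi)$ that carries finite $H^{-\sigma}$ mass, where $\sigma=\max(0,-s_1)$. Section~\ref{diff} turns this into bounds for $v$. Theorems~\ref{thm1} and~\ref{thm2} are proved in Sections~\ref{limit} and~\ref{sharp}.

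\section{Smooth initial data and the local theory}\label{local}

We need a version of the local result of \cite{CHKP} in which the time of existence depends only on $L^2$ norms.

\begin{lemma}\label{lwp}
Let $0\le s_1\le s_2$. Every $u_0\in\cH^{s_1,s_2}$ has a solution in $C([0,T],\cH^{s_1,s_2})$, where $T$ depends only on $\|u_0\|_{\cH^{0,0}}$. The solution map is Lipschitz on bounded sets.
\end{lemma}

\begin{proof}
Let $X^{\rho,b}$ be the Bourgain space with weight $\jb\xi^\rho\jb{\tau+\xi^2}^b$, on $\R$ or on $\T$. In both cases $\|f\|_{L^4_{t,x}}\lesssim\|f\|_{X^{0,2/5}}$. On $\T$ this is in \cite{Bou}, and on $\R$ it follows from the $L^6$ Strichartz estimate by interpolation.

For $0\le\theta<2\pi$ let $v_\theta=\sum_{n\in2\pi\Z}\hat v(t,n+\theta)e^{i(n+\theta)x}$. If $w$ is periodic, then $(vw)_\theta=v_\theta w$. A Galilean transformation makes $v_\theta$ periodic, so the periodic $L^4$ estimate applies to it. H\"older's inequality and Plancherel's theorem in $\theta$ give
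\[
\|vw\|_{L^2(\R^2)}\lesssim\|v\|_{X^{0,2/5}(\R)}\|w\|_{X^{0,2/5}(\T)} .
\]
Each monomial of $G(w,v)$ has at most two periodic factors. After testing against a function on the line, we pair each periodic factor with a non-periodic one and put the remaining factors in $L^4$. Since $\jb{\xi_1+\xi_2+\xi_3}^\rho\lesssim\sum\jb{\xi_j}^\rho$ for $\rho\ge0$, we obtain
\[
\|G(w,v)\|_{X^{\rho,-2/5}}\lesssim\big(\|v\|_{X^{0,2/5}}+\|w\|_{X^{0,2/5}}\big)^2\big(\|v\|_{X^{\rho,2/5}}+\|w\|_{X^{\rho,2/5}}\big).
\]
The corresponding trilinear bounds control differences, and they also hold for $|w|^2w$. The standard contraction in $X^{0,11/20}$ gives the solution, and the estimate above propagates higher regularity on the same time interval.
\end{proof}

The norm $\|w(t)\|_{L^2(\T)}$ is conserved. Hence $w$ is global, with bounds and Lipschitz dependence in $H^{s_2}(\T)$ on bounded time intervals. A solution with data in $\cH^\infty$ stays in $\cH^\infty$ as long as $\|v(t)\|_2$ is bounded.

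\section{A microscopic conservation law}\label{law}

Put $r=\nu\bar u$. Equation \eqref{nls} is the compatibility condition of $\psi_x=U\psi$ and $\psi_t=B\psi$, where $k\in\C$ and
\begin{equation}\label{lax}
U=\begin{pmatrix}k/2&u\\ r&-k/2\end{pmatrix},\qquad
B=i\begin{pmatrix}k^2/2-ur&ku+u_x\\ kr-r_x&-k^2/2+ur\end{pmatrix}.
\end{equation}
The ratio $b=\psi_1/\psi_2$ satisfies
\begin{align}
b_x&=u+kb-rb^2,\label{ricx}\\
b_t&=i\big[ku+u_x+(k^2-2ur)b-(kr-r_x)b^2\big].\label{rict}
\end{align}

\begin{lemma}\label{riccati}
There is $\epsilon_0>0$ with the following property. Let $|\Re k|\ge1$, $|k|\le4$, and suppose that $X_n=\|u\|_{H^{-s}(I_n)}\le\epsilon_0$ for all $n$. Then \eqref{ricx} has a unique solution that is uniformly small in $H^{1-s}(I_n)$. It depends Lipschitz continuously on $u$ in these uniformly local norms, and
\begin{equation}\label{bbound}
\begin{split}
\|b\|_{H^{1-s}(I_n)}&\lesssim\sum_me^{-|n-m|}X_m,\\
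\|b-(\partial-k)^{-1}u\|_{H^{1-s}(I_n)}&\lesssim\sum_me^{-|n-m|/2}X_m^3 .
\end{split}
\end{equation}
If $u$ is a smooth solution of \eqref{nls} and the hypothesis holds on a time interval, then $b$ satisfies \eqref{rict} there.
\end{lemma}

\begin{proof}
A partition of unity gives $\|(\partial-k)^{-1}f\|_{H^{1-s}(I_n)}\lesssim\sum_me^{-|n-m|}\|f\|_{H^{-s}(I_m)}$. So $b=(\partial-k)^{-1}(u-rb^2)$ is solved by contraction, and \eqref{bbound} follows from this equation and H\"older's inequality.

For a smooth solution $u$, the implicit function theorem and \eqref{ricx} show that $b$ is smooth with bounded derivatives. Put $P=1-\nu|b|^2\sim1$, $\rho=|b|^2/P$ and $S=1+2\nu\rho\sim1$. By \eqref{ricx},
\begin{equation}\label{Px}
P_x/P=-2\Re(rb)-2\nu\rho\Re k .
\end{equation}
The difference $F$ of the two sides of \eqref{rict} is bounded. By compatibility it solves $F_x=(k-2rb)F$, so $\partial_x(|F|/P)=S\,\Re k\,|F|/P$. This forces $F=0$.
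\end{proof}

\begin{lemma}\label{density}
Let $u$ be a smooth solution as in Lemma~\ref{riccati}. Let $b_1,b_2$ correspond to $k=1,2$, and put $d=b_1-b_2$. There are real functions $\varrho,\cJ$ with $\varrho_t+\cJ_x=0$, $\varrho\sim|d|^2$, and
\begin{equation}\label{fluxbound}
\Big|\int\phi\,\cJ\,dx\Big|\lesssim\|\phi\|_{C^1}\|d\|^2_{H^{1-s}(I_n)},\qquad\phi\in C_c^\infty(I_n).
\end{equation}
\end{lemma}

\begin{proof}
Let $k$ be real and $J=2\Im(\bar bu)/P$. By \eqref{ricx} and \eqref{rict} there is a nonzero solution $\psi=\psi_2(b,1)^T$ of both Lax equations. From \eqref{rict},
\[
P_t/P=2\nu\Im(\bar bu_x)+2\nu kS\Im(\bar bu).
\]
Together with \eqref{Px}, this shows that $H=\log(|\psi_2|^2P)$ satisfies $H_x=-kS$ and $H_t=2\nu kJ$. In particular $\rho_t+J_x=0$.

Now take $k=1,2$, with solutions $\psi^1,\psi^2$, and put $\omega=\det(\psi^1,\psi^2)=d\,\psi^1_2\psi^2_2$. As $U$ and $B$ are traceless,
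\[
\omega_x=-\tfrac12(b_1+b_2)\psi^1_2\psi^2_2,\qquad
\omega_t=-i\big[\tfrac32(b_1+b_2)+u-rb_1b_2\big]\psi^1_2\psi^2_2 .
\]
Let $\eta=|d|^2/(P_1P_2)=|\omega|^2e^{-H_1-H_2}$. Using
\[
\rho_1-\rho_2=\frac{\Re(\bar d(b_1+b_2))}{P_1P_2},\qquad J_1-J_2=\frac{2\Im(\bar d(u-rb_1b_2))}{P_1P_2},
\]
we find
\[
\eta_x=\rho_2-\rho_1+\eta(S_1+2S_2),\qquad
\eta_t=J_1-J_2+\frac{6\Im(\bar db_2)}{P_1P_2}-2\nu\eta(J_1+2J_2).
\]
Define $\varrho=\rho_1-\rho_2+\eta_x=\eta(S_1+2S_2)$ and $\cJ=J_1-J_2-\eta_t$. Then $\varrho_t+\cJ_x=0$ and $\varrho\sim|d|^2$. By \eqref{ricx}, $b_2=d-d_x-r(b_1+b_2)d$, and so
\[
\cJ=\frac{6\Im(\bar dd_x)}{P_1P_2}+\eta\big(6\Im(r(b_1+b_2))+2\nu(J_1+2J_2)\big).
\]
To get \eqref{fluxbound}, put $d_x$, respectively $u$, in $H^{-s}$ and all other factors in the algebra $H^{1-s}\subset H^s$.
\end{proof}

\section{Boxes and transport in phase space}\label{tubes}

Fix $0\le\sigma\le\frac14$. Let $u_0^{(n)}\in\cH^\infty$, $n\ge1$, put $u_0^{(0)}=0$, and assume that
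\begin{equation}\label{fast}
\sum_{n\ge1}\|u_0^{(n)}-u_0^{(n-1)}\|_{\cH^{-\sigma,\sigma}}<\infty .
\end{equation}
Set $M=\sum_n\|w_0^{(n)}-w_0^{(n-1)}\|_{L^2(\T)}$.

\begin{proposition}\label{main}
There are an absolute constant $c_0\in(0,1]$ and a measurable set $\cB\subset\R^2$, disjoint from $\R\times\{0\}$, with the following properties. Let $u$ be any of the solutions $u^{(n)}$ or $w^{(n)}$, and let it exist on $[0,T]$ with $T\le c_0(1+M)^{-2}$.
\begin{enumerate}
\item[(a)] If $(y,\xi)\notin\cB$ and $x=x(t)=y+2\xi t$, then
\[
\sup_{t\le T}\|u^{x,\xi}(t)\|_{H^{-1/4}}+\int_0^T\Big(\|u^{x,0}(t)\|_2^4+\jb\xi^{-2\sigma}\|u^{x,0}(t)\|^2_{H^\sigma}\Big)dt\le C .
\]
\item[(b)] For each $\varphi\in C_c^\infty(\R)$ there is a bounded function $\epsilon_\varphi(R)$, $R\ge0$, tending to $0$ as $R\to\infty$, such that for $t\le T$
\[
\iint_{\cB\cap\{|y|+|\xi|\ge R\}}\jb\xi^{-2\sigma}|V_\varphi u(t,y+2\xi t,\xi)|^2\,dy\,d\xi\le\epsilon_\varphi(R).
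\]
\end{enumerate}
The constant $C$ and the function $\epsilon_\varphi$ do not depend on $n$, $T$, $y$ or $\xi$.
\end{proposition}

Note that the length of the time interval does not depend on the non-periodic part. Until the end of Step~1 in the proof, all implicit constants are absolute.

\subsection{The boxes}
For a parameter $K\ge100$ let $\mu(\xi)=K+\jb\xi^{2\sigma}$. Since $\sigma\le\frac14$,
\begin{equation}\label{holder}
|\mu(\xi)-\mu(\xi')|\le|\xi-\xi'|^{1/2}.
\end{equation}
Define $\xi_j$ by $\int_0^{\xi_j}d\xi/\mu=j$ for $j\in\Z$, and put
\[
\mu_j=\mu(\xi_j),\qquad Q_j=[\xi_j,\xi_{j+1}),\qquad Q_j^*=[\xi_j-3\mu_j,\xi_j+3\mu_j].
\]
Then $\mu_j/2\le|Q_j|\le2\mu_j$, we have $\mu\sim\mu_j$ on $Q_j^*$, and the $Q_j^*$ have bounded overlap. Let
\[
\Delta_{jl}=1+\frac{|\xi_j-\xi_l|}{\mu_j},\qquad\kappa_{jl}=\Delta_{jl}^{-14/5}\Big(1+\frac{\mu_l}{\mu_j}\Big)^2 .
\]
By \eqref{holder}, $1+|\zeta-\xi_j|/\mu_j\sim\Delta_{jl}$ for $\zeta\in Q_l^*$, and
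\begin{equation}\label{ratio}
\mu_l/\mu_j\lesssim\Delta_{jl}^{1/2},\qquad\mu_j/\mu_l\lesssim\Delta_{jl}.
\end{equation}

\begin{lemma}\label{schur}
We have $\sum_j\kappa_{jl}\Delta_{jl}(1+\mu_l/\mu_j)\lesssim1$ for all $l$.
\end{lemma}

\begin{proof}
With $\delta=|\xi-\xi_l|$ and $\mu=\mu(\xi)$, the sum is comparable to
\[
\int\mu^{4/5}(\mu+\delta)^{-9/5}(1+\mu_l/\mu)^3\,d\xi .
\]
Where $\mu\ge\mu_l/4$, the integrand is $\lesssim(\mu_l^{4/5}+\delta^{2/5})(\mu_l+\delta)^{-9/5}$ by \eqref{holder}, and this has a bounded integral. Where $\mu<\mu_l/4$, put $N=\jb{\xi_l}$. There $\mu_l\lesssim N^{2\sigma}$ and $\jb\xi\le N/16$. This region contributes at most a constant times
\[
N^{6\sigma-9/5}\int_{|\xi|\le N}\jb\xi^{-4\sigma}d\xi\lesssim N^{2\sigma-4/5}\log(2N)\lesssim1 .\qedhere
\]
\end{proof}

Define the box operators and the local masses by
\begin{gather*}
\Pi_j=\mu_j^2(\partial-i\xi_j-\mu_j)^{-1}(\partial-i\xi_j-2\mu_j)^{-1},\\
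f_j=p*|\Pi_ju|^2,\qquad\bar f_j=\sum_l\kappa_{jl}f_l\ge f_j,\qquad Z=\sup_{t\le T}\sum_j\mu_j^{-1}\|f_j(t)\|_\infty .
\end{gather*}
For a solution in $\cH^\infty$ we have $\|\Pi_ju\|_\infty\lesssim_{u,K}(\mu_j/\jb{\xi_j})^2$. Hence $\sum_j\mu_j\sup_t\|f_j\|_\infty<\infty$, and $Z$ is continuous in $T$.

The symbol of $\Pi_l$ has modulus $\sim1$ on $Q_l^*$. A partition of unity subordinate to the $Q_l^*$ and \eqref{orth} give, for $\lambda\ge1$, $\xi\in\R$ and $|\rho|\le2$,
\begin{equation}\label{recon}
p*\Big|\Big\langle\frac{D-\xi}\lambda\Big\rangle^\rho u\Big|^2\lesssim\sum_l\sup_{\zeta\in Q_l^*}\Big\langle\frac{\zeta-\xi}\lambda\Big\rangle^{2\rho}f_l .
\end{equation}

\begin{lemma}\label{almost}
If $Z$ is sufficiently small, there are functions $R_j\ge0$ and $F_j$ on $[0,T]\times\R$ with
\begin{gather}
(\partial_t+2\xi_j\partial_x)R_j+\partial_xF_j=0,\label{transport}\\
f_j\lesssim R_j+Z^2\bar f_j,\qquad R_j\lesssim f_j+Z^2\bar f_j,\qquad|F_j|\lesssim\mu_j\bar f_j .\label{coercive}
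\end{gather}
\end{lemma}

\begin{proof}
Fix a time and pass to the frame $(\mu_j,\xi_j)$. Let $X_n=\|\tilde u\|_{H^{-s}(I_n)}$, and let $x_n$ be the centre of $I_n$ in the original coordinates. By \eqref{loc} and \eqref{recon},
\begin{equation}\label{Xn}
\mu_j\sum_np(y-x_n)X_n^2\lesssim\sum_l\Delta_{jl}^{-2s}f_l(y).
\end{equation}
With \eqref{ratio} this gives $X_n^2\lesssim Z$, so Lemma~\ref{density} applies to $\tilde u$. Regard $\varrho$ and $\cJ$ as functions of the original coordinates and set $R_j=p*(\mu_j^2\varrho)$, $F_j=p*(\mu_j^3\cJ)$. Then \eqref{transport} holds.

The linear part of $d$ is $d_0=-(\partial-1)^{-1}(\partial-2)^{-1}\tilde u$, and $\mu_j|d_0|=|\Pi_ju|$. By \eqref{loc}, \eqref{recon} and $2+2s\ge\frac{14}5$,
\[
\mu_j\sum_np(y-x_n)\|d_0\|^2_{H^{1-s}(I_n)}\lesssim\bar f_j(y).
\]
For the remainder use \eqref{bbound}, group the $x_n$ into unit intervals, and apply \eqref{Xn} to each group. This gives
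\[
\mu_j\sum_np(y-x_n)\|d-d_0\|^2_{H^{1-s}(I_n)}\lesssim\mu_j\sum_np(y-x_n)X_n^6\lesssim\mu_j^{-2}\,p*\Big(\sum_l\Delta_{jl}^{-2s}f_l\Big)^3(y).
\]
By H\"older's inequality the cube is at most $Z^2\sum_l\Delta_{jl}^{-6s}\mu_l^2f_l$. Since $6s=\frac{14}5$ and $p*f_l\le2f_l$, the right side is $\lesssim Z^2\bar f_j(y)$. Now \eqref{coercive} follows from $\varrho\sim|d|^2$ and \eqref{fluxbound}.
\end{proof}

\subsection{Proof of Proposition~\ref{main}}

\emph{Step 1: an envelope.} Let $\epsilon>0$ be a small absolute constant. Let $0<\ell\le1$, $K\ge1/\ell$, $T\le\epsilon^2\ell$ and $L_j=\ell\mu_j$. Put
\[
g_j(y)=\sup_{t\le T}(p_{L_j}*f_j)(t,y+2\xi_jt),\qquad g_j^0=p_{L_j}*f_j(0),
\]
and define $\bar g_j$ like $g_j$, with $\bar f_j$ in place of $f_j$.

Assume for now that $Z\le\epsilon$. Convolve \eqref{transport} with $p_{L_j}$, integrate along $x=y+2\xi_jt$, and use \eqref{poisson} and \eqref{coercive}. The flux contributes $\lesssim T\mu_jL_j^{-1}\bar g_j$, so
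\begin{equation}\label{gineq}
g\le C_1g^0+C_1\epsilon^2\bar g
\end{equation}
with an absolute constant $C_1$. By \eqref{poisson}, $p_{L_j}\le(1+2\mu_l/\mu_j)\,p_{L_j+L_l}*p_{L_l}$. Hence $\bar g\le\cA g$, where
\[
(\cA g)_j(y)=\sum_l\kappa_{jl}\Big(1+\frac{2\mu_l}{\mu_j}\Big)\sup_{|h|\le2\ell|\xi_j-\xi_l|}(p_{L_j+L_l}*g_l)(y+h).
\]
The operator $\cA$ is monotone and sublinear on nonnegative sequences of functions. Since $\|\sup_{|h|\le h_0}p_L(\cdot+h)\|_1\le1+h_0/L$, we have
\[
\|(\cA g)_j\|_1\lesssim\sum_l\kappa_{jl}\Delta_{jl}\|g_l\|_1,\qquad
\|(\cA g)_j\|_\infty\lesssim\sum_l\kappa_{jl}\Big(1+\frac{\mu_l}{\mu_j}\Big)\|g_l\|_\infty .
\]
By Lemma~\ref{schur} and \eqref{ratio}, $\cA$ is bounded in each of the three norms
\begin{equation}\label{norms}
\sum_j\mu_j^{-1}\|g_j\|_1,\qquad\sum_j\|g_j\|_\infty,\qquad\sum_j\mu_j\|g_j\|_\infty .
\end{equation}
We take $\epsilon$ so small that $C_1\epsilon^2\cA$ has norm at most $\frac12$ in all of them. Iterating \eqref{gineq} then gives
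\begin{equation}\label{neumann}
g\le C_1\sum_{m\ge0}(C_1\epsilon^2\cA)^mg^0 .
\end{equation}

To bound $g^0$ for the whole sequence, set
\[
A_j=\sum_n|\Pi_j(v_0^{(n)}-v_0^{(n-1)})|,\qquad\Omega_j=\sum_n\|\Pi_j(w_0^{(n)}-w_0^{(n-1)})\|_{L^2(\T)} .
\]
Then $g_j^0\lesssim p_{L_j+1}*A_j^2+\Omega_j^2$. The symbol of $\Pi_j$ is $O(\Delta_{jl}^{-2})$ on $Q_l$. So Minkowski's inequality, Lemma~\ref{schur} and \eqref{fast} give $\sum\Omega_j^2\lesssim M^2$, $\sum\mu_j\Omega_j^2<\infty$, and
\[
\Big(\sum_j\mu_j^{-1}\|A_j\|_2^2\Big)^{1/2}\lesssim\sum_n\|\mu(D)^{-1/2}(v_0^{(n)}-v_0^{(n-1)})\|_2 .
\]
The last sum tends to $0$ as $K\to\infty$, by dominated convergence. By \eqref{poisson}, $f_j\le2L_j\,p_{L_j}*f_j$. Therefore
\[
Z\le2\ell\sum_j\|g_j\|_\infty\lesssim\ell\sum_j\|g_j^0\|_\infty\lesssim\sum_j\mu_j^{-1}\|A_j\|_2^2+\ell M^2 .
\]
Choose $\ell=c(1+M)^{-2}$ with a small absolute $c$, and then $K$ large, so that this gives $Z\le\epsilon/2$. The same bound holds for $T=0$ without any assumption, so a continuity argument removes the assumption $Z\le\epsilon$. This fixes $c_0=c\epsilon^2$.

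From now on constants may depend on $K$, $\ell$ and the sequence, unless they are called absolute. Apply $\cA$ to \eqref{neumann}, and treat the two parts of the bound for $g^0$ with the first and the third norm in \eqref{norms}. We obtain functions $G_j\ge0$ and numbers $\gamma_j\ge0$, independent of $n$ and $T$, with
\begin{equation}\label{envelope}
(p_{L_j}*\bar f_j)(t,y+2\xi_jt)\le G_j(y)+\gamma_j,\qquad\sum_j\big(\mu_j^{-1}\|G_j\|_1+\mu_j\gamma_j\big)<\infty .
\end{equation}

\smallskip
\emph{Step 2: the set $\cB$.} Fix $m\in\Z$, and put
\[
a_j=\min(\mu_j,\Delta_{jm}),\qquad\mathcal I_m=\{j:|\xi_j-\xi_m|\le\mu_j^2/4\}.
\]
If $j\in\mathcal I_m$, then $a_j=\Delta_{jm}$, and $\mu_j\sim\mu_m$ by \eqref{holder}. If $j\notin\mathcal I_m$, then $a_j\ge\mu_j/4$. For $m\ne0$ define
\[
\mathcal P_m=\mu_m\sum_{j\in\mathcal I_m}p_{\mu_m\Delta_{jm}}*G_j,\qquad\cB_m=\{y:\mathcal P_m(y)>1\}.
\]
Let $\cB_0=\emptyset$ and $\cB=\bigcup_m\cB_m\times Q_m$.

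By \eqref{envelope}, $\|\mathcal P_m\|_1\lesssim\mu_m^2$. Also $\mathcal P_m(y+h)\sim\mathcal P_m(y)$ for $|h|\le4\mu_m$. Writing $E^*$ for the $4\mu_m$-neighbourhood of a set $E$, Chebyshev's inequality gives
\begin{equation}\label{badmeasure}
|\cB_m^*|\lesssim\mu_m^2 .
\end{equation}

Let $\xi\in Q_m$, $y\notin\cB_m$ and $x(t)=y+2\xi t$. We claim that
\begin{equation}\label{good}
\sup_{t\le T}\sum_ja_j^{-1}f_j(t,x(t))\lesssim1 .
\end{equation}
The indices $j\notin\mathcal I_m$ contribute at most $4Z$. For $j\in\mathcal I_m$ put $L=\mu_m\Delta_{jm}$. Then $f_j\lesssim L\,p_L*p_{L_j}*f_j$ and $|(\xi-\xi_j)t|\lesssim L$, so \eqref{envelope} gives
\[
a_j^{-1}f_j(t,x(t))\lesssim\mu_m(p_L*G_j)(y)+\mu_j\gamma_j .
\]
Summing proves \eqref{good} for $m\ne0$. For $m=0$ we have $a_j\gtrsim\mu_j$ for all $j$, because $\mu_j^2\lesssim\jb{\xi_j}$. Then \eqref{good} follows from the bound on $Z$.

\smallskip
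\emph{Step 3: local smoothing.} Along the same line put $\lambda_j=\int_0^Tf_j(t,x(t))\,dt$. We show that
\begin{equation}\label{smoothing}
\sum_ja_j\lambda_j\lesssim1 .
\end{equation}
The sum is finite, since the solution is smooth. Let $\Delta_0$ be a large absolute constant. By \eqref{good}, the terms with $\Delta_{jm}<\Delta_0$ contribute $O(1)$.

If $\Delta_{jm}\ge\Delta_0$, then $c_j=2(\xi_j-\xi)$ satisfies $|c_j|\sim\mu_j\Delta_{jm}$, by \eqref{ratio}. Let $\Psi(z)=1_{z>0}e^{-z/|c_j|}$. From \eqref{transport},
\[
\frac d{dt}\int\Psi(z-x(t))R_j\,dz=(c_jR_j+F_j)(t,x(t))-\frac1{|c_j|}\int\Psi(z-x(t))(c_jR_j+F_j)\,dz .
\]
Since $\Psi/|c_j|\lesssim p_{|c_j|}*p_{L_j}$, the envelope \eqref{envelope} gives
\[
\frac1{|c_j|}\int\Psi(z-x(t))\bar f_j\,dz\lesssim\frac{\|G_j\|_1}{|c_j|}+\gamma_j .
\]
Integrate the identity in time, divide by $c_j$, and use \eqref{coercive}. The result is
\[
\lambda_j\le C\big(\epsilon^2+\Delta_0^{-1}\big)\sum_l\kappa_{jl}\lambda_l+C\Big(\frac{\|G_j\|_1}{\mu_j\Delta_{jm}}+\gamma_j\Big),
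\]
with $C$ absolute. By \eqref{ratio}, both $\mu_j\lesssim\mu_l\Delta_{jl}$ and $\Delta_{jm}\lesssim\Delta_{lm}\Delta_{jl}$ hold with absolute constants. So $a_j\lesssim a_l\Delta_{jl}$, and Lemma~\ref{schur} gives $\sum_ja_j\kappa_{jl}\lesssim a_l$, again with an absolute constant. Multiply the inequality for $\lambda_j$ by $a_j$ and sum. The first term is absorbed if $\epsilon$ is small and $\Delta_0$ is large, and the second is summable by \eqref{envelope}. This proves \eqref{smoothing}.

\smallskip
\emph{Step 4: conclusion.} We have $a_j^2\le\mu_j\Delta_{jm}$, so $a_j^2\lesssim\jb{\operatorname{dist}(\xi,Q_j^*)}$ for all $j$. Also $\mu_j\lesssim\mu_ma_j$ and $\mu_m\sim\jb\xi^{2\sigma}$. By \eqref{loc} and \eqref{recon}, at the point $(t,x(t))$,
\begin{gather*}
\|u^{x,\xi}\|^2_{H^{-1/4}}\lesssim\sum_j\frac{f_j}{a_j},\qquad
\|u^{x,0}\|_2^4\lesssim\Big(\sum_j\frac{f_j}{a_j}\Big)\Big(\sum_ja_jf_j\Big),\\
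\|u^{x,0}\|^2_{H^\sigma}\lesssim\sum_j\mu_jf_j\lesssim\jb\xi^{2\sigma}\sum_ja_jf_j .
\end{gather*}
Thus (a) follows from \eqref{good} and \eqref{smoothing}.

For (b), use \eqref{loc} and \eqref{recon} in the frame $(\mu_m,\xi_m)$ with $\rho=-2$. This gives $\int_{Q_m}|V_\varphi u(t,x,\xi)|^2d\xi\lesssim_\varphi\bar f_m(t,x)$. Let $E\subset\cB_m$ be measurable. Since $p_{L_m}*1_{E^*}\gtrsim1$ on $E^*$, the envelope yields
\[
\int_{Q_m}\int_E|V_\varphi u(t,y+2\xi t,\xi)|^2dy\,d\xi\lesssim\int_{E^*}\bar f_m(t,y+2\xi_mt)\,dy\lesssim\int_{E^*}(G_m+\gamma_m)\,dy .
\]
By \eqref{envelope} and \eqref{badmeasure},
\[
\sum_m\mu_m^{-1}\int_{\cB_m^*}(G_m+\gamma_m)\,dy\lesssim\sum_m\big(\mu_m^{-1}\|G_m\|_1+\mu_m\gamma_m\big)<\infty .
\]
Dominated convergence gives (b). \qed

\section{Estimates for the non-periodic part}\label{diff}

Off $\cB$ we compare $u$ with $w$ directly. To avoid the cubic term, which we do not control, we work with an entry of the transfer matrix. For a function $f$ on $I$, let $\mathsf T(z,z')$ solve
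\[
\partial_z\mathsf T=\begin{pmatrix}0&f\\ \nu\bar f&0\end{pmatrix}\mathsf T,\qquad\mathsf T(z',z')=\mathrm{Id},
\]
and put $\tau[f]=\mathsf T_{12}$. Write $\tau[f](z,z')=\int_{z'}^zf+\mathcal R[f](z,z')$. The Neumann series shows that, for $f,g$ small in $H^{-s}(I)$ and with norms taken in that space on the right,
\begin{equation}\label{remainder}
\sup_{z'\in I}\|(\mathcal R[f]-\mathcal R[g])(\cdot,z')\|_{H^{1-s}(I)}\lesssim(\|f\|^2+\|g\|^2)\|f-g\| .
\end{equation}

\begin{lemma}\label{twobody}
If $u$ is a smooth solution, then $\tau=\tau[u(t)]$ is antisymmetric in $(z,z')$ and
\[
(i\partial_t+\partial_z^2+\partial_{z'}^2)\tau=2\nu\big(|u(t,z)|^2+|u(t,z')|^2\big)\tau .
\]
\end{lemma}

\begin{proof}
Let $\Psi$ be a matrix solution of both Lax equations for $k=0$, with determinant $1$. Then $\mathsf T=\Psi(z)\Psi(z')^{-1}$, so $\tau=\Psi_{12}(z)\Psi_{11}(z')-\Psi_{11}(z)\Psi_{12}(z')$. For $k=0$ the Lax equations give $\partial_x^2\psi_1=u_x\psi_2+ur\psi_1$ and $\partial_t\psi_1=i(u_x\psi_2-ur\psi_1)$. Hence $\Psi_{11}$ and $\Psi_{12}$ both solve $(i\partial_t+\partial_x^2)\psi_1=2\nu|u|^2\psi_1$.
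\end{proof}

\begin{proposition}\label{compact}
In the setting of Proposition~\ref{main}, the norms $\|v^{(n)}(t)\|_{H^{-\sigma}}$, $t\le T$, are bounded uniformly in $n$ and $T$. If $\sigma>0$, the functions $v^{(n)}(t)$ lie in a fixed compact subset of $H^{-\sigma}(\R)$.
\end{proposition}

\begin{proof}
We drop the index $n$, and call $(t,x,\xi)$ \emph{good} if $(x-2\xi t,\xi)\notin\cB$. Fix nonnegative $\chi_+\in C_c^\infty(0,1)$ and $\chi_-\in C_c^\infty(-1,0)$ with integral $1$, and let
\[
\varphi(\zeta)=\iint_{z'<\zeta<z}\chi_+(z)\chi_-(z')\,dz\,dz'\in C_c^\infty(I).
\]

\emph{Step 1: scaling and weights.} Replace $u$ and $w$ by $hu(h^2t,hx)$ and $hw(h^2t,hx)$, with $h>0$ small, and transform $\cB$ and $T$ accordingly. Statements (a) and (b) persist, with constants depending on $h$. In addition, with constants independent of $h$,
\begin{equation}\label{small}
\|u^{x,\xi}\|_{H^{-1/4}}+\|w^{x,\xi}\|_{H^{-1/4}}\lesssim h^{1/4}\ \text{ at good points},\qquad\|w^{x,0}\|_2\lesssim h^{1/2}\ \text{ everywhere}.
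\end{equation}
Also $\|w^{x,0}\|_{H^\sigma}\lesssim_h1$ by the periodic theory.

Let $W:[1,\infty)\to[1,\infty)$ be nondecreasing, with $W(\lambda R)\le2\lambda^\sigma W(R)$ for $\lambda\ge1$. Put
\begin{gather*}
\varpi(x,\xi)=W(\jb x+|\xi|)\jb\xi^{-2\sigma},\\
\cE(t,x)=\int\varpi(x,\xi)|V_\chi v(t,x,\xi)|^2d\xi,\qquad\cE(t)=\int\cE(t,x)\,dx .
\end{gather*}
Uniformly in $W$ and $x$,
\begin{equation}\label{weight}
1\lesssim\frac{\varpi(x,\xi)}{\varpi(x,\xi')}\le\Big(\frac{\jb{\xi'}}{\jb\xi}\Big)^{1/2}\quad(|\xi|\le|\xi'|),\qquad\varpi(x,\xi)\lesssim W(\jb x)\jb\xi^{-\sigma}.
\end{equation}
Moreover $\varpi(y+2\xi t,\xi)\sim_h\varpi(y,\xi)$ for $t\le T$.

If $\sigma=0$ we take $W=1$. If $\sigma>0$, then by (b) and the convergence of $v_0^{(n)}$ we can choose $W$ tending to infinity so slowly that
\begin{equation}\label{data}
\cE(0)+\sup_{t\le T}\iint_{\text{not good}}\varpi|V_\varphi v(t)|^2\,dx\,d\xi\lesssim_h1
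\end{equation}
uniformly in $n$. For $\sigma=0$ this bound holds as well. We shall prove $\cE(t)\lesssim_h1$, which gives both assertions. Replacing $W$ by $\min(W,N)$ and letting $N\to\infty$ at the end, we may assume that $\cE$ is bounded in $t$.

\smallskip
\emph{Step 2: the nonlinear remainder.} Fix $(t,x)$. Let $X_v=\|v^{x,\xi}\|_{H^{-s}}$, $X_w=\|w^{x,\xi}\|_{H^{-s}}$ and $\delta=\tau[u^{x,\xi}]-\tau[w^{x,\xi}]$. At good points, \eqref{remainder} and \eqref{small} give
\begin{equation}\label{deltalin}
\sup_{z,z'\in I}\Big|\delta(z,z')-\int_{z'}^zv^{x,\xi}\Big|\lesssim Y:=X_v^3+X_w^2X_v .
\end{equation}
We claim that
\begin{equation}\label{Ybound}
\int_{\text{good}}\varpi\,Y^2\,d\xi\lesssim h\,\cE(t,x).
\end{equation}
By \eqref{weight}, $\varpi(x,\xi)\lesssim\jb{\xi-\zeta}^{1/2}\varpi(x,\zeta)$ for all $\xi,\zeta$. Interpolation gives
\[
X_v^6\le\|v^{x,\xi}\|^4_{H^{-1/4}}\|v^{x,\xi}\|^2_{H^{-9/10}}\lesssim h\int\jb{\xi-\zeta}^{-9/5}|V_\chi v(x,\zeta)|^2d\zeta .
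\]
As $\frac95-\frac12>1$, this handles the first term of $Y$. For the second, $\varpi X_v^2\lesssim\cE(t,x)$ for every $\xi$, and $\int X_w^4\,d\xi\lesssim\|w^{x,0}\|_2^4\lesssim h^2$ by Young's inequality. This proves \eqref{Ybound}.

The integral $\int_{z'}^zv^{x,\xi}$ is, up to sign, the Fourier transform at $\xi$ of $v^{x,0}$ restricted to an interval. By \eqref{weight}, $\varpi(x,\cdot)$ is an $A_2$ weight with a uniform constant. The Hilbert transform is bounded on $L^2$ with such a weight \cite{HMW}. So for every probability measure $\mathfrak p$ on $I^2$ that does not depend on $\xi$,
\begin{equation}\label{deltabound}
\int_{\text{good}}\varpi\int|\delta|^2\,d\mathfrak p\,d\xi\lesssim\cE(t,x).
\end{equation}

\smallskip
\emph{Step 3: the forcing term.} Still for fixed $(t,x)$, put $g=(u+w)^{x,0}$ and
\[
\mathcal F(\xi)=\sum_\pm\int_I\Big|\int\chi_\pm(z)\,(|u|^2-|w|^2)(x+z)\,\tau[w^{x,\xi}](z,z')\,dz\Big|\,dz' .
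\]
We claim that there is a function $\Gamma(\xi)$ with
\begin{equation}\label{forcing}
\mathcal F(\xi)\lesssim\Gamma(\xi)\|v^{x,0}\|_{H^{-\sigma}}\big(\|g\|_{H^\sigma}+\jb\xi^\sigma\|g\|_2\big),\qquad\int\jb\xi^\sigma\Gamma^2\,d\xi\lesssim_h1 .
\end{equation}
Note that $(|u|^2-|w|^2)(x+\cdot)=\Re(\overline{v^{x,0}}g)$ on $I$. By \eqref{remainder}, $\mathcal R[w^{x,\xi}]$ has size $O(X_w^3)$ in $H^{1-s}(I)$. Write $\hat w=V_\chi w(x,\cdot)$. H\"older's inequality gives $X_w^6\lesssim\|\hat w\|_2^4\int\jb{\xi-\zeta}^{-6s}|\hat w(\zeta)|^2d\zeta$, and therefore $\int\jb\xi^\sigma X_w^6\,d\xi\lesssim_h1$.

If $\sigma=0$, take $\Gamma^2=\int|\tau[w^{x,\xi}]|^2d\mathfrak p'$, where $\mathfrak p'$ is the normalized measure $|v^{x,0}g|(z)\,dz\,dz'$ on $I^2$. Then \eqref{forcing} follows from the Cauchy--Schwarz inequality and Plancherel's theorem.

Let $\sigma>0$. By duality it suffices to bound $\chi_\pm\tau[w^{x,\xi}](\cdot,z')$ as a multiplier for the norm $\|\cdot\|_{H^\sigma}+\jb\xi^\sigma\|\cdot\|_2$. The part $\mathcal R$ has multiplier norm $O(X_w^3)$. The linear part equals
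\[
\frac1{2\pi}\int\hat w(\zeta)\,\frac{e^{i(\zeta-\xi)z}-e^{i(\zeta-\xi)z'}}{i(\zeta-\xi)}\,d\zeta ,
\]
so its multiplier norm is at most a constant times
\[
\Gamma_1(\xi)=\int\frac{|\hat w(\zeta)|}{\jb{\zeta-\xi}}\Big(1+\frac{\jb\zeta^\sigma}{\jb\xi^\sigma}\Big)d\zeta .
\]
Let $\jb\xi\sim N$ with $N$ dyadic. Use the Cauchy--Schwarz inequality where $\jb\zeta\not\sim N$ and Young's inequality where $\jb\zeta\sim N$. This gives
\[
\|\Gamma_1\|_{L^2(\jb\xi\sim N)}\lesssim N^{-\sigma}\log(2N)\,\|w^{x,0}\|_{H^\sigma}.
\]
Thus \eqref{forcing} holds with $\Gamma=\Gamma_1+X_w^3$.

\smallskip
\emph{Step 4: Gronwall's inequality.} Let $\Lambda(t,x,\xi)=\iint\chi_+(z)\chi_-(z')\,\delta\,dz\,dz'$. By \eqref{deltalin}, $|\Lambda-V_\varphi v|\lesssim Y$ at good points.

Fix $(y,\xi)\notin\cB$ and let $x=y+2\xi t$. On $I$ the function $e^{-i\xi^2t}u^{x,\xi}$ is a Galilean transform of $u$, and the same holds for $w$. Also $\tau[e^{i\theta}f]=e^{i\theta}\tau[f]$. Apply Lemma~\ref{twobody} to both solutions, subtract, and integrate by parts against $\chi_+\chi_-$. Using antisymmetry, we get
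\[
\Big|\frac d{dt}\big(e^{-i\xi^2t}\Lambda(t,y+2\xi t,\xi)\big)\Big|\lesssim\big(1+\|u^{x,0}\|_2^2\big)\int|\delta|\,d\mathfrak p+\mathcal F(\xi),
\]
where $\mathfrak p$ is the normalized measure $(1+|u(t,x+z)|^2)\,dz\,dz'$ on $I^2$. By \eqref{forcing}, (a) and the Cauchy--Schwarz inequality in time,
\[
|\Lambda(t,y+2\xi t,\xi)|^2\lesssim_h|\Lambda(0,y,\xi)|^2+\int_0^tE(t',y+2\xi t',\xi)\,dt',
\]
where
\[
E=\int|\delta|^2d\mathfrak p+\jb\xi^{2\sigma}\Gamma^2\|v^{x,0}\|^2_{H^{-\sigma}} .
\]
By \eqref{deltabound}, \eqref{forcing} and \eqref{weight}, $\int_{\text{good}}\varpi E\,d\xi\lesssim_h\cE(t,x)$. Multiply the inequality for $\Lambda$ by $\varpi$ and integrate over $(y,\xi)\notin\cB$. With \eqref{deltabound} at time $0$ this gives
\[
\iint_{\text{good}}\varpi|\Lambda(t)|^2dx\,d\xi\lesssim_h\cE(0)+\int_0^t\cE(t')\,dt' .
\]
Finally $\cE(t)\sim\iint\varpi|V_\varphi v(t)|^2$, with constants independent of $h$ and $W$. Combining this with \eqref{data} and \eqref{Ybound},
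\[
\cE(t)\le Ch\,\cE(t)+C_h+C_h\int_0^t\cE(t')\,dt' .
\]
Fix $h$ with $Ch\le\frac12$. Gronwall's inequality completes the proof.
\end{proof}

\section{Existence and uniqueness of the limit}\label{limit}

In this section we prove Theorem~\ref{thm1}. By the symmetry $u\mapsto\bar u(-t,x)$ it suffices to consider $t\ge0$. Every sequence in $\cH^\infty$ that converges to $u_0$ in $\cH^{-\sigma,\sigma}$ has a subsequence satisfying \eqref{fast} with $M\le1+\|w_0\|_{L^2(\T)}$. We put
\[
T=c_0(2+\|w_0\|_{L^2(\T)})^{-2}.
\]
This time step does not change along the flow, so it is enough to work on $[0,T]$.

\subsection{The case $s_1\ge0$}
Apply Proposition~\ref{compact} with $\sigma=0$ to a constant sequence. It shows that $\|v(t)\|_2$ cannot blow up on $[0,T]$. Hence solutions with data in $\cH^\infty$ are global.

Now let smooth data converge to $u_0$ in $\cH^{s_1,s_2}$. Along a subsequence, the solutions are bounded in $\cH^{0,0}$ on $[0,T]$, by the same proposition. Finitely many applications of Lemma~\ref{lwp} show that they converge in $C([0,T],\cH^{s_1,s_2})$. So the local solution with datum $u_0$ is global. Applying Lemma~\ref{lwp} near this solution gives local Lipschitz dependence on every bounded time interval.

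\subsection{The case $s_1<0$}
Let $\sigma=-s_1\in(0,\frac14]$. The periodic parts depend continuously on their data in $H^{s_2}(\T)$, so we may assume $s_2=\sigma$. It suffices to show that if smooth data converge to $u_0$ in $\cH^{-\sigma,\sigma}$, then the solutions converge in $C([0,T],\cH^{-\sigma,\sigma})$. The limit is then independent of the sequence and continuous in $u_0$. We prove that every sequence satisfying \eqref{fast}, with $M$ as above, has a convergent subsequence, and that any two such limits agree.

\smallskip
\emph{Step 1: large spectral parameter.} Let $u=u^{(n)}$. All bounds in this step are uniform in $n$. Statement (a) holds for $\xi=0$ and every $y$. With $\|f\|_*^2=\sup_y\int_0^Tp*|f|^2(t,y)\,dt$, it gives
\begin{equation}\label{vertical}
\sup_{t,y}\|u^{y,0}(t)\|_{H^{-1/4}}+\|\jb D^\sigma u\|_*+\sup_y\int_0^T\|u^{y,0}\|_2^4\,dt\lesssim1 .
\end{equation}
For large $K_1$ let $\Sigma=\{k:|\Re k|\ge\max(K_1,|\Im k|/3)\}$. For $k\in\Sigma$ we use the frame $(\mu,0)$ with $\mu=|\Re k|$. By \eqref{loc}, \eqref{orth} and \eqref{vertical}, the norms $X_m=\|\tilde u\|_{H^{-s}(I_m)}$ satisfy $\sum_mp(y-m/\mu)X_m^2\lesssim\mu^{-1/2}$.

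So Lemma~\ref{riccati} applies with the parameter $k/\mu$. In the original variables it yields a solution $b(t,x;k)$ of \eqref{ricx} and \eqref{rict} with
\begin{equation}\label{blarge}
\|b\|_\infty\lesssim|k|^{-1/4},\qquad\Big|\int_Jrb\,dx\Big|+\Big|\int\phi\,rb^2\,dx\Big|\lesssim_\phi|k|^{-1/2},
\end{equation}
for intervals $|J|\le1$ and $\phi\in C_c^\infty(\R)$. Since $kb+u=b_x+rb^2$,
\begin{equation}\label{recover}
\Big|\int\phi\,(kb+u)\,dx\Big|\lesssim_\phi|k|^{-1/4}.
\end{equation}
We also have
\[
b=(\partial-k)^{-1}(u-rb^2),\qquad kb+u=\partial(\partial-k)^{-1}u-k(\partial-k)^{-1}(rb^2).
\]
On $\Sigma$ we have $|i\zeta-k|\sim|\zeta|+|k|$ for real $\zeta$. So \eqref{orth}, \eqref{vertical} and \eqref{blarge} give
\begin{equation}\label{bL2}
\|b\|_*\lesssim|k|^{-1},\qquad\|kb+u\|_*\lesssim|k|^{-\sigma}.
\end{equation}

\smallskip
\emph{Step 2: compactness.} Fix $k\in\Sigma$ and test \eqref{rict} against $\phi$. Integrate by parts in the terms with $u_x$ and $r_x$, and use \eqref{ricx}. This gives
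\[
\Big|\frac d{dt}\int\phi\,b\,dx\Big|\lesssim_{k,\phi}1+\|u\|^2_{L^2(\operatorname{supp}\phi)},
\]
and the right side is bounded in $L^2(0,T)$ by \eqref{vertical}. Together with \eqref{recover}, this shows that the functions $t\mapsto\int\phi\,u^{(n)}dx$ are equicontinuous. The $w^{(n)}$ converge in $C([0,T],H^\sigma(\T))$. The $v^{(n)}(t)$ lie in a compact subset of $H^{-\sigma}(\R)$, on which the norm topology agrees with that of distributions. By the Arzel\`a--Ascoli theorem, a subsequence of $u^{(n)}$ converges in $C([0,T],\cH^{-\sigma,\sigma})$.

By Lemma~\ref{riccati}, the functions $b^{(n)}(\cdot\,;k)$ then converge uniformly to the Riccati solution of the limit, and \eqref{recover} passes to the limit.

\smallskip
\emph{Step 3: the transfer matrix in time.} Return to $u=u^{(n)}$ and define
\[
\theta(t,x;k)=i\int_0^t\big[(kr-r_x)b+ur\big](t',x)\,dt' .
\]
For $\phi\in C_c^\infty(I)$ with integral $1$, integration by parts and \eqref{ricx} give
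\[
\int\phi\,\theta\,dx=i\int_0^t\!\!\int\Big(\phi\,r\big(2(kb+u)-rb^2\big)+\phi'rb\Big)dx\,dt' .
\]
This is $O(|k|^{-\sigma})$ by \eqref{vertical}, \eqref{blarge} and \eqref{bL2}, and the same holds for all translates of $\phi$. Compatibility of the Lax equations gives $\theta_x=(rb)(t)-(rb)(0)$. So \eqref{blarge} controls the oscillation of $\theta$ on unit intervals, and
\begin{equation}\label{theta}
|\theta(t,x;k)|\lesssim|k|^{-\sigma},\qquad k\in\Sigma .
\end{equation}

Fix $x$, and let $\Phi(t;k)$ solve $\Phi_t=B(t,x;k)\Phi$ with $\Phi(0)=\mathrm{Id}$. It is entire in $k$, of order at most $2$, and has determinant $1$. By \eqref{rict}, $e^{\theta-ik^2t/2}(b,1)^T$ solves $\psi_t=B\psi$. If $\psi$ solves this equation for $-\bar k$, then $(\bar\psi_2,\nu\bar\psi_1)^T$ solves it for $k$. Hence, for $k\in\Sigma$,
\begin{equation}\label{factor}
\Phi(t)=\mathsf M(t)\begin{pmatrix}e^{ik^2t/2+\overline{\theta(-\bar k)}}&0\\0&e^{-ik^2t/2+\theta(k)}\end{pmatrix}\mathsf M(0)^{-1},\qquad
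\mathsf M=\begin{pmatrix}1&b(k)\\ \nu\,\overline{b(-\bar k)}&1\end{pmatrix}.
\end{equation}
In particular $|\Phi|\lesssim e^{|k|^2/2}$ on $\Sigma$, uniformly in $n$.

On $\C\setminus\Sigma$ we have $\Re k^4\ge c|k|^4-C$. Multiplying by $e^{-\epsilon k^4}$ and letting $\epsilon\to0$ gives the Phragm\'en--Lindel\"of principle in the following form: an entire function of order at most $2$ that is bounded on $\partial\Sigma$ satisfies the same bound on $\C\setminus\Sigma$. On $\partial\Sigma$ we have $\Re k^2\le-\frac45|k|^2+C$, so the principle applies to $e^{k^2}\Phi$. We obtain $|\Phi|\lesssim e^{|k|^2}$ on $\C$, uniformly in $n$.

\smallskip
\emph{Step 4: uniqueness.} Let $u$ and $u'$ be two limits with the same initial datum, and take $K_1$ large enough for both. Fix $(t,x)$. By Montel's theorem, along subsequences the matrices $\Phi^{(n)}(t;\cdot)$ of the two approximating sequences converge to entire functions $\Phi$ and $\Phi'$ of order at most $2$ and determinant $1$.

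For each $k\in\Sigma$, the identity \eqref{factor} passes to the limit, with some numbers $\theta$, $\theta'$ satisfying \eqref{theta}. The initial data agree, so $\mathsf M(0)=\mathsf M'(0)$. The exponentials $e^{\pm ik^2t/2}$ therefore cancel in $\Phi\Phi'^{-1}$, and by \eqref{blarge} and \eqref{theta}
\[
\Phi\Phi'^{-1}=\mathrm{Id}+O(|k|^{-\sigma})\quad\text{on }\Sigma .
\]
By the Phragm\'en--Lindel\"of principle and Liouville's theorem, $\Phi=\Phi'$. Applying both matrices to the vector $(b(0,x;k),1)^T$ gives $b(t,x;k)=b'(t,x;k)$. Letting $k\to\infty$ in \eqref{recover}, we conclude that $u=u'$. This proves Theorem~\ref{thm1}. \qed

\section{Failure of well-posedness}\label{sharp}

We prove Theorem~\ref{thm2}. Fix $A\in(0,\frac12]$ and $T>0$. The solution with datum $A$ is $Ae^{-2i\nu A^2t}$. If \eqref{range} fails, one of the following three cases occurs.

\subsection{The case $s_1<-\frac14$}
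Write $u=e^{-2i\nu A^2t}(A+z)$, so that
\begin{equation}\label{zeq}
iz_t+z_{xx}=2\nu\big[A^2(z+\bar z)+A(2|z|^2+z^2)+|z|^2z\big].
\end{equation}
Take $z(0)=N^{-1/4}\phi(x/N)e^{iNx}$ with $0\ne\hat\phi\in C_c^\infty(I)$. Then $\|z(0)\|_{H^{s_1}}\sim N^{1/4+s_1}\to0$ as $N\to\infty$. For large $N$ and $0\le t\le1$, Duhamel's formula and Gronwall's inequality give $\|\hat z\|_1\lesssim N^{-1/4}$ and $\|z\|_2\lesssim N^{1/4}$.

Let $\zeta=e^{-2i\nu A^2t}e^{it\partial_x^2}z(0)$, which obeys the same bounds. The equation for $z-\zeta$ has two sources. The nonlinear terms of \eqref{zeq} are $O(1)$ in $L^2$. The term $2\nu A^2\bar\zeta$ oscillates with frequency $\sim N^2$ relative to the free flow, so its Duhamel integral is $O(N^{-7/4})$ in $L^2$. Hence $\|z-\zeta\|_2\lesssim1$, and the nonlinear terms in the bracket in \eqref{zeq} equal $A(2|\zeta|^2+\zeta^2)+O_{L^2}(N^{-1/4})$. Moreover
\[
|\zeta|^2=N^{-1/2}|\phi(x/N-2t)|^2+o_{L^2}(1).
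\]
Let $y$ be the projection of $z$ to the frequencies $|\xi|\le1$. This projection annihilates $z(0)$ and $\zeta^2$, and it fixes $|\zeta|^2$. So $y(0)=0$ and
\[
iy_t+y_{xx}=2\nu A^2(y+\bar y)+4\nu AN^{-1/2}|\phi(x/N-2t)|^2+o_{L^2}(1).
\]
It follows that $\|y(t)\|_2=4A\|\phi\|_4^2\,t+O(t^2)+o(1)$ as $N\to\infty$, with the $O(t^2)$ term uniform in $N$. For a small fixed $t>0$, the norm $\|v(t)\|_{H^{s_1}}\gtrsim\|y(t)\|_2$ does not tend to $0$.

\subsection{The case $s_2<0$}
Let $N\in2\pi\mathbb N$ and $A,\alpha\in[0,1]$. The periodic solution with datum $A+\alpha e^{iNx}$ satisfies
\begin{equation}\label{twomode}
w=Ae^{-2i\nu(A^2+2\alpha^2)t}+\alpha e^{-2i\nu(\alpha^2+2A^2)t}e^{iNx-iN^2t}+O_{L^2(\T)}(\alpha N^{-4/5})
\end{equation}
for $t\le T_1$, where $T_1>0$ is absolute. Indeed, the two explicit terms solve \eqref{nls} up to errors of amplitude $O(\alpha)$ at the frequencies $-N$ and $2N$. Both errors have modulation $2N^2+O(1)$. After a time cutoff their norm in $X^{0,-2/5}$ is $O(\alpha N^{-4/5})$, and the difference estimate from the proof of Lemma~\ref{lwp} gives \eqref{twomode}.

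Take $\alpha=1$. If $s_2<0$, the data converge to $A$ in $H^{s_2}(\T)$ as $N\to\infty$. The mean of $w(t)$ converges to $Ae^{-2i\nu A^2t}e^{-4i\nu t}$, so the solution map is discontinuous.

\subsection{The case $s_1\ge-\frac14$ and $0\le s_2<|s_1|$}
Suppose that the solution map is continuous at $A$. Then there is $\delta\in(0,1]$ such that smooth data with $\|v_0\|_{H^{s_1}}\le\delta$ and $\|w_0-A\|_{H^{s_2}}\le\delta$ satisfy $\|v(t)\|_{H^{s_1}}\le1$ on $[0,T]$.

Fix such a $w_0$, and let $\zeta$ be a smooth periodic solution of the equation linearized at $w$. Let $\phi$ be real, with $\hat\phi\in C_c^\infty(\R)$ and $\|\phi\|_2=1$. The function $v_L=L^{-1/2}\phi(x/L)\zeta(t,x)$ solves \eqref{veq} up to an error $O(L^{-1/2})$ in every $H^m(\R)$. By Gronwall's inequality, the exact solution with the same datum is $v_L+o(1)$ in $H^m(\R)$ as $L\to\infty$. Also $\|v_L(t)\|_{H^{s_1}(\R)}\to\|\zeta(t)\|_{H^{s_1}(\T)}$. By homogeneity in $\zeta$,
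\[
\|\zeta(t)\|_{H^{s_1}(\T)}\le\frac2\delta\,\|\zeta(0)\|_{H^{s_1}(\T)} .
\]
Integrating along segments, we find that any two smooth periodic data within distance $\delta$ of $A$ in $H^{s_2}(\T)$ satisfy
\begin{equation}\label{lip}
\|w(t)-w'(t)\|_{H^{s_1}(\T)}\le\frac2\delta\,\|w_0-w_0'\|_{H^{s_1}(\T)},\qquad t\le T .
\end{equation}

Fix a small $t>0$, and let $w_0=A+\alpha e^{iNx}$ with $\alpha=\frac\delta2\jb N^{-s_2}$ and $N\to\infty$.

If $s_1>s_2$, take $w_0'=w_0+\delta/2$. By \eqref{twomode}, the Fourier coefficients of $w(t)$ and $w'(t)$ at frequency $N$ differ by $\gtrsim\alpha$. The left side of \eqref{lip} is then $\gtrsim N^{s_1-s_2}\to\infty$, while the right side equals $1$.

If $s_1<-s_2$, then $s_2<\frac14$, and we take $w_0'=A$. By \eqref{twomode}, the means of $w(t)$ and $w'(t)$ differ by at least $cAt\alpha^2-C\alpha N^{-4/5}\gtrsim N^{-2s_2}$. The right side of \eqref{lip} is $O(N^{s_1-s_2})=o(N^{-2s_2})$.

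Both alternatives contradict \eqref{lip}, and Theorem~\ref{thm2} is proved. \qed

\end{document}
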